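\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\setR}{\mathbb{R}}
\newcommand{\setZ}{\mathbb{Z}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\opt}{\mathrm{OPT}}

\title{Geometric Set Cover for Rectilinear Polygons:\\
An $O(\log\log \opt)$-Approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Let $P$ be a rectilinear polygon with $n$ edges that may have holes. We want to write $P$ as a union of as few axis-parallel rectangles as possible. The best approximation factor known for this set cover problem has been $O(\sqrt{\log n})$, obtained by Kumar and Ramesh in 1999.

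We give a deterministic polynomial time algorithm with factor $O(\log\log \opt)$, and we prove the same bound for the integrality gap of the covering linear program. The algorithm builds a family of rectangles in which any two members are disjoint or cross, and of which only $O(\log\log\opt)$ are needed to cover any one rectangle in $P$. Within this family an optimal cover is a minimum cut. We also show that the bound is special to the plane: for covering rectilinear polytopes in $\setR^3$ by boxes the integrality gap is logarithmic.
\end{abstract}

\section*{Introduction}

Let $P$ be a polygon in the plane whose $n$ edges are horizontal or vertical. It may have holes, and it need not be connected. A \emph{cover} of $P$ is a collection of axis-parallel rectangles whose union is exactly $P$. The rectangles may overlap. We want to find a cover of minimal cardinality, and we denote this cardinality by $\opt$. This is the set cover problem whose elements are the points of $P$ and whose sets are the rectangles contained in $P$. It arises in picture compression and in the fabrication of masks for integrated circuits.

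The problem is one of the oldest in geometric set cover. Masek showed that it is NP-hard (see~\cite{GJ79}), and Culberson and Reckhow~\cite{CR94} showed this for polygons without holes. Berman and DasGupta~\cite{BD97} ruled out an approximation scheme unless $\mathrm{P}=\mathrm{NP}$. A natural lower bound for $\opt$ is the size of a largest \emph{antirectangle}, which is a set of points of $P$ no two of which lie in a common rectangle inside $P$. Chaiken et al.~\cite{CKSS81} proved that the two numbers agree if $P$ is convex in both axis directions, and Gy\H{o}ri~\cite{G84} proved that one direction suffices. In general they differ, and Erd\H{o}s asked whether their ratio is bounded (see~\cite{CKSS81}).

Franzblau~\cite{F89} gave an algorithm with approximation factor $2$ for polygons without holes and $O(\log\opt)$ in general. Kumar and Ramesh~\cite{KR03} obtained the factor $O(\sqrt{\log n})$. To our knowledge this has not been improved, although in the experiments of Heinrich-Litan and L\"ubbecke~\cite{HL06} the value $\opt^*$ of the linear programming relaxation was always very close to $\opt$.

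The usual way to beat the logarithmic factor in geometric set cover is through \emph{epsilon-nets}. In the form needed for covering, an epsilon-net for a collection $\T$ of objects is a subcollection that covers every point lying in at least $\epsilon|\T|$ of the objects. Nets of size $\frac1\epsilon g(\frac1\epsilon)$ lead to the approximation factor $O(g(\opt))$~\cite{BG95,ERS05}. In this way Clarkson and Varadarajan~\cite{CV07} obtained a constant factor for unit cubes in $\setR^3$, and Laue~\cite{L08} for the translates of any fixed polytope in $\setR^3$. Laue's proof reduces the polytopes to planar objects that do not pierce each other. Rectangles do pierce each other, and for them this approach meets a barrier. Pach and Tardos~\cite{PT13} constructed collections of rectangles whose epsilon-nets have size $\Omega(\frac1\epsilon\log\frac1\epsilon)$.

We show that the barrier disappears when a whole region has to be covered. We compute in deterministic polynomial time a cover of $P$ with at most
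\[
  \bigl(4\lceil\log\log(2\,\opt^*)\rceil+2\bigr)\cdot\opt^*
\]
rectangles (Theorem~\ref{thm:main}). Logarithms are binary. Since $\opt^*\le\opt=O(n)$, this improves the factor of Kumar and Ramesh exponentially. It also gives a counterpart to the bound of Pach and Tardos: if every point in the union of $\T$ lies in an $\epsilon$-fraction of the rectangles of $\T$, then this union is the union of $O(\frac1\epsilon\log\log\frac1\epsilon)$ rectangles. In $\setR^3$ the barrier returns, and the integrality gap is logarithmic (Theorem~\ref{thm:space}).

Our proof goes in the direction opposite to Laue's. We pass to a family in which \emph{every} two rectangles that meet pierce each other. Covering the union of such a family turns out to be a minimum cut problem. The main work is to find one such family that covers each rectangle of $P$ with very few members. We call it a \emph{frame}.

Some of the ingredients are familiar. The partial order on piercing rectangles has been used for independent sets~\cite{LNO04} and appears in~\cite{PT13}. The exchange property in Lemma~\ref{lem:splice} is a strong form of the switching property in Hoffman's abstract flows~\cite{H74}. Cutting $s^2$ columns into $s$ slabs is the square root recursion of van Emde Boas~\cite{E77}. What is new is the construction of frames, and in particular the way the rectangles from different recursive calls are made to pierce each other.

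If the rectangles are not allowed to overlap, the problem is of a different nature and can be solved exactly by bipartite matching; see~\cite{E09}. An optimal partition can have quadratically many more rectangles than an optimal cover.

\section{Frames for Rectilinear Polygons}

Formally, $P$ is a nonempty finite union of closed axis-parallel rectangles, and all rectangles have nonempty interior. We first make the problem discrete and introduce a more general kind of instance that is suitable for recursion. Then we treat a single slab, and finally we put slabs together.

\subsection{From Polygons to Brick Systems}

The lines through the edges of $P$ form a grid. We number its columns from left to right and its rows from bottom to top, and we identify a grid cell with the pair $(x,y)\in\setZ^2$ of its column and row. The polygon is the union of a set $\Pi$ of $O(n^2)$ cells. A rectangle inside $P$ can be enlarged to the union of the cells that meet its interior, and this is again a rectangle inside $P$. So from now on a \emph{rectangle} is a set $I\times J\subseteq\setZ^2$, where $I$ and $J$ are nonempty finite intervals of integers. The fractional cover number $\opt^*$ is the value of the linear program
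\[
  \min \sum_{R\subseteq\Pi} \lambda(R)
  \qquad\text{s.t.}\qquad
  \sum_{R\ni c}\lambda(R)\ge 1\ \ \text{for all } c\in\Pi,
  \qquad \lambda\ge0,
\]
with one variable for each rectangle $R\subseteq\Pi$. Clearly $1\le\opt^*\le\opt$.

\begin{lemma}\label{lem:columns}
The grid has fewer than $2\,\opt^*$ columns.
\end{lemma}

\begin{proof}
Each vertical grid line carries an edge of $P$. So we can choose a cell of $\Pi$ next to the line whose neighbor across the line is not in $\Pi$. A rectangle in $\Pi$ that contains this cell has a side on the line. Add the constraints of the chosen cells, one for each line. Every variable occurs at most twice, so there are at most $2\,\opt^*$ lines.
\end{proof}

\begin{definition}
For rectangles $A=I\times J$ and $A'=I'\times J'$ we write
\[
  A\preceq A' \qquad\text{if}\qquad I\supseteq I' \text{ and } J\subseteq J'.
\]
A family of rectangles is \emph{crossing} if any two members that meet are comparable under $\preceq$.
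\end{definition}

The relation $\preceq$ is a partial order. If $A\preceq A'$, the two rectangles form a possibly degenerate cross with horizontal bar $A$ and vertical bar $A'$.

\begin{definition}
A \emph{brick system} $\B$ is a finite set of pairwise disjoint rectangles, called \emph{bricks}. It has \emph{width $s$} if it lies within $s$ consecutive columns. A rectangle $Q$ is \emph{admissible} for $\B$ if every cell of $Q$ lies in a brick $B$ with $B\preceq Q$.

A \emph{$k$-frame} for $\B$ is a crossing family $\C$ of admissible rectangles such that every admissible rectangle is contained in the union of at most $k$ members of $\C$.
\end{definition}

Thus an admissible rectangle passes vertically through every brick that it meets. It stays admissible if we restrict it to a subinterval of its columns. Note that the $k$ members that cover it may extend beyond it.

Our starting point is the brick system $\B_\Pi$ that consists of the maximal horizontal runs of cells of $\Pi$, each of height one. A rectangle is admissible for $\B_\Pi$ if and only if it is contained in $\Pi$.

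\subsection{Frames Inside a Slab}

A \emph{slab} is a set of consecutive columns. Its first and its last column are its \emph{borders}. A brick \emph{spans} the slab if it meets both borders. Throughout this subsection we fix a slab with $s$ columns, and we assume that every brick system of width $s$ has a $k$-frame. Our goal is a frame that is only slightly worse in general, but is much better for rectangles that meet a border.

\begin{lemma}\label{lem:border}
Let $\B$ be a brick system in the slab in which no brick spans the slab. Then $\B$ has a $(k+2)$-frame such that every admissible rectangle that meets a border is contained in a single member.
\end{lemma}

\begin{proof}
Let $a$ be the first and $b$ the last column of the slab. Call a brick \emph{left} if it meets column $a$, \emph{right} if it meets column $b$, and \emph{inner} otherwise. Each brick has exactly one of these types.

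Let $H$ be the union of the left bricks. Every nonempty row of $H$ is an interval that starts in column $a$ and lies in a single brick. For $(x,y)\in H$ let $J(x,y)$ be the maximal interval of rows that contains $y$ and satisfies $\{x\}\times J(x,y)\subseteq H$. Then
\begin{equation}\label{eq:monotone}
  J(x',y)\supseteq J(x,y)\qquad\text{for } a\le x'\le x .
\end{equation}
For $J=J(x,y)$, let $X$ be the set of columns in which $J$ is a maximal interval of rows of $H$. By~\eqref{eq:monotone}, $X$ is an interval. The rectangles $X\times J$ obtained in this way partition $H$, and we call them \emph{steps}. The \emph{shadow} of the step $S=X\times J$ is the rectangle
\[
  \hat S=[a,\max X]\times J\subseteq H .
\]
We have the following two properties.
\begin{enumerate}
\item[(i)] If a brick $B\in\B$ meets $\hat S$, then $B\preceq\hat S\preceq S$.
\item[(ii)] If the steps $S$ and $S'$ share a row, and $S'$ equals $S$ or lies to its left, then $\hat S\preceq\hat S'\preceq S'$.
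\end{enumerate}
For (i), note that $B$ is a left brick with a row $y\in J$. Since $(\max X,y)\in H$, this cell belongs to $B$. So the columns of $B$ include $[a,\max X]$, and its rows lie in $J(\max X,y)=J$. Property (ii) follows from~\eqref{eq:monotone}.

We define steps and shadows for the right bricks by the mirror image of this construction. The steps of both sides and the inner bricks form a new brick system $\B'$ of width $s$. Let $\C'$ be a $k$-frame for $\B'$, and let $\C$ consist of $\C'$ and all shadows. We show that $\C$ is the desired frame. By symmetry we only argue for the left side.

\emph{The members of $\C$ are admissible for $\B$.} For shadows this is (i). Let $c$ be a cell of some $C\in\C'$. It lies in a brick $S\in\B'$ with $S\preceq C$. Either $S$ is an inner brick of $\B$, or $S$ is a step. In the second case the brick $B\in\B$ that contains $c$ satisfies $B\preceq S\preceq C$ by (i).

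\emph{The family $\C$ is crossing.} Shadows of different sides are disjoint. Two shadows of the same side that meet are comparable by (ii). Finally, suppose that a shadow $\hat S$ and a member $C\in\C'$ share a cell $c$. The step $S'$ that contains $c$ shares a row with $S$, and it equals $S$ or lies to its left. Since $C$ is admissible for $\B'$, property (ii) gives $\hat S\preceq S'\preceq C$.

\emph{Admissible rectangles are covered.} Let $Q=I\times J$ be admissible for $\B$. For each $y\in J$ the row $I\times\{y\}$ lies in a single brick of $\B$, and we give $y$ the type of this brick. Split $J$ into maximal intervals of equal type, which we call \emph{runs}. If $J_0$ is a left run and $y\in J_0$, then $I\times J_0$ lies in the shadow of the step that contains $(\max I,y)$. If $Q$ meets a border, then $J$ is a single left or right run, and one shadow contains $Q$.

In general, remove the lowest run from $Q$ unless it is inner, and do the same with the highest run. Two shadows cover what was removed. It suffices to show that the remaining rectangle $Q'$, if it is not empty, is admissible for $\B'$, because then $k$ members of $\C'$ cover it.

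The rows of an inner brick that meets $Q'$ lie in a single inner run. So this brick precedes $Q'$ in the order $\preceq$. Now let $J_0$ be a left run of $Q'$. It is neither the lowest nor the highest run of $Q$. Hence, in the rows directly below and above $J_0$, no column of $I$ belongs to $H$. This means that $J(x,y)=J_0$ for all $(x,y)\in I\times J_0$. So $I\times J_0$ lies in a single step $X\times J_0$, and $X\times J_0\preceq Q'$.
\end{proof}

Next we allow bricks that span the slab. We call their rows \emph{full}. A \emph{block} is a rectangle that consists of all columns of the slab and a maximal interval of full rows.

\begin{lemma}\label{lem:slab}
Every brick system $\B$ in the slab has a $(k+3)$-frame $\C$ with the following properties.
\begin{enumerate}
\item[(a)] Every admissible rectangle that meets a border is covered by at most two members of $\C$.
\item[(b)] If a block $K$ meets a member $C\in\C$, then $K\preceq C$.
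\end{enumerate}
\end{lemma}

\begin{proof}
We merge each block into the row below it. Let $\pi\colon\setZ\to\setZ$ satisfy $\pi(y)=\pi(y-1)$ if $y$ is full, and $\pi(y)=\pi(y-1)+1$ otherwise. The map $\pi$ is nondecreasing and onto. Each of its fibers consists of one row that is not full, followed by the rows of the block directly above it, if there is one.

A brick $I\times J$ that does not span the slab has no full row, since bricks are disjoint. The images $I\times\pi(J)$ of these bricks are therefore disjoint. They form a brick system $\B^\circ$ without spanning bricks. Let $\C^\circ$ be the frame for $\B^\circ$ from Lemma~\ref{lem:border}. The \emph{lift} of a rectangle $R=I\times J$ is $R^\uparrow=I\times\pi^{-1}(J)$. Let $\C$ consist of all blocks and of the lifts of the members of $\C^\circ$.

Lifting preserves unions, disjointness and the order $\preceq$. So the lifts form a crossing family. If a lift meets a block $K$, it contains all rows of $K$, because these lie in one fiber. Since the blocks are pairwise disjoint, this proves (b), and it shows that $\C$ is crossing.

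Blocks are admissible for $\B$. Consider a cell $(x,y)$ of a lift $R^\uparrow$ with $R\in\C^\circ$. If $y$ is full, the cell lies in a spanning brick $B$ and a block $K$ with $B\preceq K\preceq R^\uparrow$. Suppose that $y$ is not full. The cell $(x,\pi(y))$ lies in the image of a brick $B\in\B$, and this image precedes $R$. Hence $B\preceq R^\uparrow$. Since $y$ is the only row of its fiber that is not full, we also have $(x,y)\in B$. So the lifts are admissible too.

Finally, let $Q=I\times J$ be admissible for $\B$. If the lowest rows of $Q$ are full, one block covers them. Let $J_1$ be the rest of $J$. We may assume that $J_1$ is not empty. Its lowest row is not full, so every fiber that meets $J_1$ has its lowest row in $J_1$. Thus each cell of $Q^\circ=I\times\pi(J_1)$ is the image of a cell of $Q$ in a row that is not full. The brick $B\preceq Q$ containing that cell has no full rows. So its rows lie in $J_1$, and its image precedes $Q^\circ$. Hence $Q^\circ$ is admissible for $\B^\circ$. It is covered by $k+2$ members of $\C^\circ$, and by one member if $Q$ meets a border. The lifts of these members cover $I\times J_1$.
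\end{proof}

\subsection{From Slabs to the Whole Polygon}

A rectangle either lies inside one slab, or it consists of two pieces at slab borders and a piece made of whole slabs. In both cases only one piece has to be covered recursively.

\begin{lemma}\label{lem:square}
If every brick system of width $s$ has a $k$-frame, then every brick system of width $s^2$ has a $(k+4)$-frame.
\end{lemma}

\begin{proof}
Let $\B$ have width $s^2$. Cut its columns into $s$ slabs of $s$ columns each. For the $i$-th slab, let $\B_i$ consist of the nonempty intersections of the bricks with the slab, and let $\C_i$ be the frame for $\B_i$ from Lemma~\ref{lem:slab}. A rectangle inside the slab is admissible for $\B_i$ if and only if it is admissible for $\B$.

We also form a coarse brick system $\B^*$ of width $s$, whose columns are the slabs. For each brick $I\times J\in\B$ that spans at least one slab it has the brick $I^*\times J$, where $I^*$ is the interval of slabs contained in $I$. A coarse rectangle expands to an ordinary one when each slab is replaced by its columns. A coarse rectangle is admissible for $\B^*$ if and only if its expansion is admissible for $\B$. Take a $k$-frame for $\B^*$, and let $\C^*$ be the family of its expansions. We put
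\[
  \C=\C^*\cup\C_1\cup\dots\cup\C_s .
\]
All members of $\C$ are admissible for $\B$.

Each of the $s+1$ families is crossing, and members of different families $\C_i$ are disjoint. Suppose that $C^*\in\C^*$ meets $C\in\C_i$. Then $C^*$ contains all columns of the $i$-th slab, and all its rows are full in $\B_i$. So there is a block $K$ of $\B_i$ with $C^*\preceq K$ that contains the part of $C^*$ in this slab. This block meets $C$, and property (b) gives $C^*\preceq K\preceq C$. Hence $\C$ is crossing.

Let $Q$ be admissible for $\B$. If $Q$ lies in one slab, then $k+3$ members cover it. Otherwise, consider the parts of $Q$ in the first and in the last slab that it meets. Each of them meets a border of its slab, so by (a) they are covered by four members in total. The part in between is either empty or the expansion of a rectangle that is admissible for $\B^*$. It is covered by $k$ members of $\C^*$.
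\end{proof}

A brick system of width $2$ has a $2$-frame: take, in each of the two columns, the maximal vertical runs of cells that lie in bricks. These rectangles are admissible and pairwise disjoint, and each column of an admissible rectangle lies in one of them. By induction, every brick system of width $2^{2^j}$ has a $(4j+2)$-frame.

The construction takes polynomial time. For a polygon with at most $w\ge2$ columns we use $j=\lceil\log\log w\rceil$, so that $W=2^{2^j}\le w^2$. A call of width $s^2$ makes $s+1$ calls of width $s$, one for each slab and one for $\B^*$. The total width therefore at most doubles from one level of the recursion to the next, and there are at most $2^{j+1}W$ calls. The number of rows that contain bricks never increases, and the work in each call is polynomial in the numbers of columns and of such rows. Applying this to $\B_\Pi$ we have proved the following.

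\begin{theorem}\label{thm:frame}
Let $\Pi$ lie within $w\ge2$ consecutive columns. In polynomial time one can compute a crossing family $\C$ of rectangles contained in $\Pi$ such that every rectangle contained in $\Pi$ is covered by at most $4\lceil\log\log w\rceil+2$ members of $\C$.
\end{theorem}

\section{From Crossing Families to Minimum Cuts}

Let $\C$ be a finite crossing family. We want to cover the union of $\C$ by as few members as possible. For a cell $c$ of the union let $\C(c)$ be the set of members that contain $c$. Any two of them meet, so they form a chain under $\preceq$, which we read in increasing order. Two such chains can be joined at any common member.

\begin{lemma}\label{lem:splice}
Let $A\in\C$ contain the cells $c=(x,y)$ and $c'=(x',y')$, and let $c''=(x',y)$. Then
\[
  \C(c'')=\{C\in\C(c): C\preceq A\}\ \cup\ \{C\in\C(c'): A\preceq C\}.
\]
\end{lemma}

\begin{proof}
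The cell $c''$ lies in $A$. So every member of $\C(c'')$ is comparable with $A$. A member $C\preceq A$ contains all columns of $A$. Whether it contains a cell of $A$ therefore depends only on the row, and it contains $c''$ if and only if it contains $c$. A member $C\succeq A$ contains all rows of $A$. So it contains $c''$ if and only if it contains $c'$.
\end{proof}

Define a directed graph $G$ whose vertices are the members of $\C$, a source $\sigma$ and a sink $\tau$. For every cell of the union, with chain $A_1\prec\dots\prec A_m$, we add the arcs of the path
\[
  \sigma\to A_1\to\dots\to A_m\to\tau .
\]
The next lemma says that this creates no further paths.

\begin{lemma}\label{lem:paths}
The inner vertices of every path from $\sigma$ to $\tau$ in $G$ form the chain $\C(c)$ of some cell $c$.
\end{lemma}

\begin{proof}
Let the path be $\sigma,A_1,\dots,A_m,\tau$. We show by induction on $i$ that the chain of some cell $c_i$ begins with $A_1,\dots,A_i$. For $i=1$ take a cell that gave rise to the arc $\sigma\to A_1$. Given $c_i$ with $i<m$, let $c'$ be a cell that gave rise to the arc $A_i\to A_{i+1}$. Lemma~\ref{lem:splice}, applied to $A_i$, $c_i$ and $c'$, yields $c_{i+1}$. Finally, apply the lemma to $A_m$, $c_m$ and a cell that gave rise to the arc $A_m\to\tau$. The resulting chain is exactly $A_1,\dots,A_m$.
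\end{proof}

So a subfamily of $\C$ covers the union if and only if it separates $\sigma$ from $\tau$ in $G$. By Menger's theorem, the minimum size of such a separator equals the maximum number of paths from $\sigma$ to $\tau$ without common inner vertices. One maximum flow computation finds both. Choosing one cell for each of the paths by Lemma~\ref{lem:paths}, we obtain an exact min-max relation.

\begin{theorem}\label{thm:cut}
Let $\C$ be a crossing family with union $\Pi$. In time polynomial in $|\C|$ and $|\Pi|$ one can compute a subfamily $\F\subseteq\C$ that covers $\Pi$ and a set $Z\subseteq\Pi$ with $|Z|=|\F|$ such that no member of $\C$ contains two cells of $Z$.
\end{theorem}

It is essential that the whole union has to be covered, since the cell $c''$ of Lemma~\ref{lem:splice} must again be one of the elements. The rectangles of Pach and Tardos also form a crossing family, but there only the points of large depth have to be covered.

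\section{From Minimum Cuts to Set Cover}

Given the polygon $P$, we compute the family $\C$ of Theorem~\ref{thm:frame}. By Lemma~\ref{lem:columns}, every rectangle in $\Pi$ is covered by at most
\[
  k=4\lceil\log\log(2\,\opt^*)\rceil+2
\]
members of $\C$. In particular every single cell is covered, so the union of $\C$ is $\Pi$. We then compute $\F$ and $Z$ by Theorem~\ref{thm:cut}, and we output the cover $\F$.

Each member of $\C$ contains at most one cell of $Z$. So each rectangle $R\subseteq\Pi$ contains at most $k$ cells of $Z$. For an optimal fractional cover $\lambda$ this gives
\[
  |\F|=|Z|\le\sum_{c\in Z}\ \sum_{R\ni c}\lambda(R)
  =\sum_{R\subseteq\Pi}\lambda(R)\,|R\cap Z|\le k\cdot\opt^* .
\]
The linear program is used only in the analysis. Replacing each cell of $Z$ by its center, we arrive at our main theorem.

\begin{theorem}\label{thm:main}
Let $P$ be a rectilinear polygon, possibly with holes, and let $k=4\lceil\log\log(2\,\opt^*)\rceil+2$. A deterministic polynomial time algorithm computes a cover $\F$ of $P$ by axis-parallel rectangles with
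\[
  |\F|\le k\cdot\opt^*\le k\cdot\opt .
\]
It also computes a set of $|\F|$ points of $P$ of which at most $k$ lie in any axis-parallel rectangle inside $P$.
\end{theorem}

For $k=1$ such a point set would be an antirectangle. So the min-max equality of~\cite{CKSS81,G84} extends to all rectilinear polygons in a relaxed form: there are always $\opt$ points of which only $O(\log\log\opt)$ lie in a common rectangle.

We can also state the result in the language of epsilon-nets. Let $\T$ be a finite collection of closed axis-parallel rectangles in $\setR^2$, and suppose that every point of its union $P$ lies in at least $\epsilon|\T|$ of them. Enlarge each of them to the grid of $P$ and give it the weight $1/(\epsilon|\T|)$. This is a fractional cover, so $\opt^*\le1/\epsilon$.

\begin{corollary}
If every point in the union of $\T$ lies in at least $\epsilon|\T|$ rectangles of $\T$, then this union is the union of at most $\frac1\epsilon\bigl(4\lceil\log\log\frac2\epsilon\rceil+2\bigr)$ axis-parallel rectangles.
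\end{corollary}

As in a weak epsilon-net, these rectangles need not belong to $\T$.

\section{From Polygons to Polytopes in $\setR^3$}

Now let $\Omega\subseteq\setZ^3$ be a finite set of cells, which we view as a union of unit cubes. We want to cover it by axis-parallel boxes contained in $\Omega$. The numbers $\opt$ and $\opt^*$ are defined as before. For $N=|\Omega|$ the greedy algorithm gives $\opt\le(1+\ln N)\,\opt^*$~\cite{L75}. We show that this is tight up to a constant factor.

A \emph{$4$-adic interval} is an open interval $(i4^{-\ell},(i+1)4^{-\ell})\subseteq(0,1)$ with integers $i,\ell\ge0$. We use the following result of Pach and Tardos. It is Lemma~2.1 in the arXiv version of~\cite{PT13} with $c=4$, as applied there in the proof of Theorem~1.

\begin{lemma}[Pach and Tardos]\label{lem:PT}
Let $r\ge2$ and $d=3r-4$. There is a family $\R$ of $(d+1)4^{d-1}$ open rectangles, each a product of two $4$-adic intervals of length at least $4^{-d}$, with the following property. Every subfamily that covers all points lying in at least $r$ members of $\R$ has at least $|\R|/2$ members.
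\end{lemma}

We first make this family discrete. Cut $(0,1)$ into the points $i4^{-d}$ and the open intervals between them, and number these $2\cdot4^d-1$ pieces from left to right. The $4$-adic intervals of length at least $4^{-d}$ become intervals of integers, which we call \emph{basic}. Two basic intervals are nested or disjoint. Disjoint ones are never adjacent, because a piece that is a single point lies between them. The members of $\R$ become rectangles in $\setZ^2$. Let $\Pi_0$ be their union, and let $E\subseteq\Pi_0$ be the set of cells that lie in at least $r$ of them.

\begin{lemma}\label{lem:nonew}
Every rectangle contained in $\Pi_0$ is contained in a member of $\R$.
\end{lemma}

\begin{proof}
Let $I\times J\subseteq\Pi_0$, and let $L$ be the smallest basic interval that contains $I$. The maximal basic intervals properly contained in $L$ are disjoint and not adjacent, and none of them contains $I$. So they do not cover $I$. Choose $x\in I$ outside all of them. Every basic interval that contains $x$ contains $L$, and hence $I$. Choose $y\in J$ in the same way. The cell $(x,y)$ lies in some member of $\R$, and this member contains $I\times J$.
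\end{proof}

By Lemmas~\ref{lem:PT} and~\ref{lem:nonew}, at least $|\R|/2$ rectangles inside $\Pi_0$ are needed to cover $E$. We use the third dimension to make the other cells of $\Pi_0$ almost free. Let $m=|\Pi_0|\le4^{2d+1}$ and
\[
  \Omega=\bigl\{(c,z): c\in\Pi_0,\ 1\le z\le 2m,\ \text{and $z$ is even or } c\notin E\bigr\}.
\]
A box inside $\Omega$ that contains a cell $(c,z)$ with $c\in E$ lies within layer $z$, because neither $(c,z-1)$ nor $(c,z+1)$ is in $\Omega$. There are $m$ even layers, and therefore $\opt\ge m|\R|/2$.

For a fractional cover, give weight $1$ to the box $\{c\}\times[1,2m]$ for each $c\in\Pi_0\setminus E$. Give weight $1/r$ to the box $R\times\{z\}$ for each $R\in\R$ and each even layer $z$. Since $|\R|\ge r$, we get
\[
  \opt^*\le m+\frac{m|\R|}{r}\le\frac{2m|\R|}{r}.
\]
So $\opt/\opt^*\ge r/4$, while $N\le2m^2\le2^{8d+5}\le2^{24r}$. Letting $r$ grow proves our last theorem.

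\begin{theorem}\label{thm:space}
There are arbitrarily large $N$ and unions of $N$ unit cubes in $\setR^3$ for which the problem of covering by axis-parallel boxes satisfies $\opt\ge\frac{1}{96}\log N\cdot\opt^*$.
\end{theorem}

A set of cells no two of which lie in a common box inside $\Omega$ has size at most $\opt^*$. So the analogue of the question of Erd\H{o}s has a negative answer in $\setR^3$.

\section{Conclusions and Open Problems}

We have lowered the approximation factor for covering a rectilinear polygon by rectangles from $O(\sqrt{\log n})$ to $O(\log\log\opt)$, and the bound holds against the fractional optimum. Both the dimension and the requirement to cover the whole polygon matter. The integrality gap is logarithmic in $\setR^3$, and the pair $(\Pi_0,E)$ shows that it is also logarithmic in the plane if only prescribed cells have to be covered.

We do not know whether a constant factor is possible. It would follow if $k$-frames with an absolute constant $k$ could be computed for all polygons. The planar question of Erd\H{o}s also remains open. By Theorem~\ref{thm:main} it is now, up to a factor $O(\log\log\opt)$, the question of how much smaller than $\opt^*$ a largest antirectangle can be.

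\end{document}
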